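\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tny}{\mathrm{tiny}}
\newcommand{\crs}{\mathsf{crs}}
\newcommand{\pp}{\mathsf{pp}}
\newcommand{\vk}{\mathsf{vk}}
\newcommand{\xk}{\mathsf{xk}}
\newcommand{\ck}{\mathsf{ck}}
\newcommand{\com}{\mathsf{com}}
\newcommand{\Setup}{\mathsf{Setup}}
\newcommand{\Prove}{\mathsf{Prove}}
\newcommand{\Verify}{\mathsf{Verify}}
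\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Sel}{\mathsf{Sel}}
\newcommand{\Vote}{\mathsf{Vote}}
\newcommand{\iO}{\mathsf{iO}}
\newcommand{\Zero}{\mathsf{Zero}}
\newcommand{\Exm}{\mathsf{Ex}}
\newcommand{\cnt}{\mathrm{cnt}}
\newcommand{\pparagraph}[1]{\bigskip\noindent{\bf #1}}

\begin{document}

\title{Differential privacy cannot be amplified efficiently}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For statistical tasks, the parameter $\delta$ of differential privacy (DP) can be driven from an inverse polynomial to an exponentially small value with polynomially many more samples. This amplification theorem underlies the result of Blanc, Pires, and Pitassi that every privacy measure obeying four natural axioms is equivalent to DP. They asked whether the amplification, or the equivalence, can be made computationally efficient.

We answer both questions negatively. Under the decisional Diffie--Hellman assumption, plain subsampling is the optimal efficient way to reduce $\delta$, up to a constant factor. There is a task with an efficient $(\eps,\delta)$-DP algorithm on $n$ samples for which every efficient algorithm on $m$ samples has $\delta'=\Omega(n\delta/m)$. Using indistinguishability obfuscation, we prove the same bound for distribution-free, improper PAC learning. With subexponential security, this gives a concept class that is learnable in polynomial time with negligible $\delta$, but is not learnable in polynomial time with pure DP or replicably. Finally, given exponentially secure signatures, we show that the axioms do not imply DP efficiently even if their scaling operation is required to be efficient.
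\end{abstract}

\section{Introduction}

Differential privacy has two parameters, and one of them is usually an afterthought.

\begin{definition}[Differential privacy, \cite{DMNS06,DKMMN06}]
Two datasets are \emph{neighbors} if they differ in one record. A randomized algorithm $\mcM:X^n\to Y$ is \emph{$(\eps,\delta)$-DP} if
\[
\Pr[\mcM(S)\in E]\le e^{\eps}\Pr[\mcM(S')\in E]+\delta
\]
for all neighbors $S,S'$ and all $E\subseteq Y$. The case $\delta=0$ is \emph{pure} DP.
\end{definition}

There is a theorem behind the habit of ignoring $\delta$. Bun et al.\ \cite{BGH23} showed that if a statistical task with finitely many outputs has an $(O(1),O(1/n^3))$-DP algorithm on $n$ samples, then it has an $(\eps',\delta')$-DP algorithm on $\poly(n,\log(1/\delta'))/\eps'$ samples, for all $\eps'$ and $\delta'$. Blanc, Pires, and Pitassi \cite{BPP25} built on this to show that the choice of definition hardly matters either. DP satisfies four simple axioms, and any privacy measure satisfying them can be traded for DP at a polynomial cost in samples.

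These conversions can take exponential time. Blanc et al.\ leave open whether efficient amplification exists, and whether their equivalence has an efficient version, perhaps under different axioms \cite[Section~4]{BPP25}.

\begin{question}\label{q:main}
If a task has a polynomial-time private algorithm with small $\delta$, must it have one with much smaller $\delta$?
\end{question}

The one general efficient method known is subsampling. Running an $(\eps,\delta)$-DP algorithm on $n$ random records out of $m$ is $(\eps,n\delta/m)$-DP \cite{BBG18}. This leaves the product of $\delta$ and the sample size unchanged. That product is the quantity one wants to be small, because publishing a random record with probability $n\delta$ is $(0,\delta)$-DP. Our main result is that nothing better is possible.

\begin{quote}
\textsl{In polynomial time, the product of $\delta$ and the sample size cannot in general be reduced by more than a constant factor.}
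\end{quote}

Below, $\lambda$ is the size parameter of the task, and efficient means polynomial in $\lambda$.

\begin{theorem}[Subsampling is optimal]\label{thm:task}
Assume the decisional Diffie--Hellman (DDH) problem is hard. Let $n$ and $1/\delta$ be polynomially bounded, with $\delta\le 1/n$, $\eps\le1$, and $n\ge(16/\eps)\log_2(2/\delta)$. Some statistical task is always solved by an efficient $(\eps,\delta)$-DP algorithm on $n$ samples, yet every efficient $(\eps',\delta')$-DP algorithm that solves it with probability $1/2$ from $m$ samples has
\[
\delta'\ge\frac1{36}\cdot\frac{n\delta}{m}.
\]
This holds even for $\eps'=\lambda/2$.
\end{theorem}

So efficient DP is an infinite hierarchy, with a different level for each polynomial value of $1/(n\delta)$. If DDH is subexponentially hard, the hierarchy continues down to $\delta=2^{-\lambda^{\Omega(1)}}$.

A statistical task can prescribe the format of its answers, and our hard task does. One could hope that amplification survives for PAC learning, where any circuit that predicts well is acceptable. Our second theorem shows that the same hierarchy appears there. We state its most notable case.

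\begin{theorem}[Pure and approximate private learning differ in polynomial time]\label{thm:pac}
Assume subexponentially secure indistinguishability obfuscation and SXDH. There is a class of polynomial-size circuits that is efficiently PAC learnable with $(\eps,2^{-\lambda^{\Omega(1)}})$-DP, but that has no efficient PAC learner with pure DP, proper or improper.
\end{theorem}

The class has $2^{\poly(\lambda)}$ members, so polynomially many examples suffice for an inefficient pure learner \cite{KLNRS11}. The class also has no efficient replicable learner.

Lastly, we return to the axioms. Say that a privacy measure $\mcP$ \emph{efficiently implies DP} if the following holds. Whenever an efficient $\mcP$-private algorithm solves a task with failure probability $o(1)$, some efficient $(1,\delta)$-DP algorithm with negligible $\delta$ solves it with failure probability $1/2$. A polynomial-time version of the main theorem of \cite{BPP25} would give this with $\delta=2^{-\lambda}$.

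\begin{theorem}[The axioms do not imply DP efficiently]\label{thm:axioms}
Assume DDH.
\begin{enumerate}
\item Fix $\eps>0$ and a function $\delta(n)=2^{-o(n)}$. If every $(\eps,\delta(n))$-DP algorithm on $n$ samples is $\mcP$-private, then $\mcP$ does not efficiently imply DP.
\item Assume also short signatures (Assumption~\ref{ass:short}). There is a measure that satisfies all four axioms, is scaled by subsampling, and does not efficiently imply DP.
\end{enumerate}
\end{theorem}

The first part rules out every adjustment of the axioms that still admits approximate DP. The second rules out the natural adjustment that excludes it, which is to require efficient scaling.

\medskip
\noindent{\bf Organization of Paper.}
Section~\ref{sec:framework} fixes the model and the assumptions. Section~\ref{sec:overview} outlines the arguments, and Section~\ref{sec:discussion} covers earlier work and open problems. Section~\ref{sec:prelims} collects common tools. Sections~\ref{sec:task}, \ref{sec:pac}, and \ref{sec:axioms} prove the three theorems in order. Appendix~\ref{app:proofs} constructs the proof systems they use.

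\section{Our Framework}\label{sec:framework}

\begin{definition}[Statistical task, \cite{BGH23}]
A \emph{statistical task} consists of a family of distributions over $X$ and a set of valid answers for each one. An algorithm $\mcM:X^n\to Y$ \emph{solves it with probability $\gamma$} if, for each $\mcD$ in the family and $S\sim\mcD^n$, the answer $\mcM(S)$ is valid with probability at least $\gamma$.
\end{definition}

In $(\alpha,\beta)$-PAC learning of a class $\mathcal F$, the records are pairs $(x,f(x))$ with $f\in\mathcal F$ and $x$ drawn from an arbitrary distribution. With probability $1-\beta$, the learner must output a circuit whose error is at most $\alpha$. For every task, privacy is required on \emph{all} datasets, including those that no distribution in the family would produce.

Tasks and algorithms are indexed by $\lambda$, and records have $\poly(\lambda)$ bits. Our upper bounds are uniform polynomial-time algorithms, which may draw exactly uniform integers from a given range. Our lower bounds hold against polynomial-size circuits, for all sufficiently large $\lambda$. Numerical parameters are rational and efficiently computable.

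\subsection{Privacy measures and the axioms}

Following \cite{BPP25}, a \emph{privacy measure} assigns a number $\mcP(\mcM)\ge0$ to each algorithm, and $\mcM$ is \emph{$\mcP$-private} if $\mcP(\mcM)\le1$. Their axioms are as follows.
\begin{enumerate}
\item \emph{Preprocessing.} Permuting the records, or applying one map $X\to X$ to each record, does not increase $\mcP$.
\item \emph{No blatant non-privacy.} Let $\mcM$ be $\mcP$-private and let $S\sim\mcD^n$, where no point has mass above $1/(100n^2)$. No adversary can turn $\mcM(S)$ into $n$ guesses that cover $0.9n$ records of $S$ in expectation.
\item \emph{Strong composition.} For some $c<1$, the joint release of $\ell$ algorithms of measure at most $\eps$ is $\mcP$-private whenever $\eps\ell^c\cdot\mathrm{polylog}(n)\le1$.
\item \emph{Linear scalability.} If $\mcM$ is $\mcP$-private and $k\ge\poly(n,1/\beta)$, some algorithm on $kn$ samples has measure $O(1/k)$ and solves with failure probability $O(\beta)$ every task that $\mcM$ solves with failure probability $\beta$.
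\end{enumerate}

\subsection{Cryptographic assumptions}

Our constructions have an integer parameter $K=K(\lambda)\ge1$ with $\log K=o(\lambda)$. A quantity is \emph{tiny} if it is $(\lambda K)^{-\omega(1)}$. In particular, $2^{-\Omega(\lambda)}$ is tiny. A primitive is \emph{$K$-secure} if every adversary of size $\poly(\lambda K)$ has tiny advantage. For polynomial $K$ this is ordinary security. Subexponential security implies $K$-security for all $K\le2^{\lambda^a}$, for some $a>0$. Polynomial-time reductions with polynomial loss preserve $K$-security.

We use groups of prime order $p>2^\lambda$ with efficiently recognizable elements, and write $[a]=g^a$ for a fixed generator $g$. DDH says that $([a],[b],[ab])$ is indistinguishable from a uniform triple. SXDH says that DDH holds in both source groups of a bilinear map $G_1\times G_2\to G_T$. An \emph{indistinguishability obfuscator} $\iO$ maps a circuit to one computing the same function, and its outputs on equivalent circuits of equal size are indistinguishable. See \cite{JLS21} for a construction.

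Only the second part of Theorem~\ref{thm:axioms} uses the next assumption.

\begin{assumption}[Short signatures]\label{ass:short}
There are a constant $c_0\ge1$ and a $\poly(\kappa)$-time signature scheme for $\kappa$-bit messages with two properties. All valid signatures lie in a set $\Sigma_\kappa$ of size at most $2^{c_0\kappa}$, from which one can sample uniformly in polynomial time. For large $\kappa$, no chosen-message adversary of size $2^\kappa$ forges with probability above $2^{-\kappa}$.
\end{assumption}

Waters signatures \cite{Wat05} consist of two group elements. They satisfy Assumption~\ref{ass:short} if computational Diffie--Hellman is $p^{\Omega(1)}$-hard in bilinear groups of order $p$.

\section{Technical Overview}\label{sec:overview}

\subsection{Overview of Theorem~\ref{thm:task}: Subsampling is optimal}

Each record holds a signature on a random message. The task is to output a proof of knowledge of some signed message. A proof is made under one of $K$ \emph{tags}, which the prover chooses. Under almost every tag, the distribution of the proof does not depend on which signature was used. Under one secret tag $\tau^*$, the signed message can be read from the proof.

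The honest algorithm picks a random record and a random tag, so it exposes a given record with probability $O(1/(Kn))$. No efficient algorithm can do better. It cannot recognize $\tau^*$, so it uses $\tau^*$ with probability about $1/K$. It cannot forge, so the message then revealed belongs to one of its $m$ records. Hence $\delta'=\Omega(1/(Km))$.

The delicate point is the privacy of the honest algorithm. The parameters of the proof system arrive inside the dataset and may be malicious. If they could make every tag revealing, the algorithm would not be private. We therefore arrange that a tag $\tau$ is revealing only when a determinant of the form $c-ab-\tau$ vanishes. For every choice of $a,b,c$ there is one such tag, and DDH hides which one it is.

\subsection{Overview of Theorem~\ref{thm:pac}: PAC learning}

A learner cannot be told to output a proof, so we make proofs necessary for prediction. Each example contains an obfuscated program that returns the label when it is given a valid proof.

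This creates a conflict. The learner must succeed on every distribution, so every example should carry a signature. But then a hypothesis could use the signature in a test example to unlock that same example, and would need no training. We resolve this by ordering the examples. Example $i$ carries a signature on $i$, and its program requires a proof of knowledge of a signature on a \emph{smaller} index. The honest learner privately picks a low quantile $\theta$ and proves that it holds a signature on an index at most $\theta$.

For the lower bound, the hypothesis is an arbitrary circuit, and we cannot extract a proof from it. We trace it in two stages by changing the programs in the test examples. First we disable the tags one at a time, and find a tag on which the hypothesis depends. This stage does not use $\tau^*$, so it finds $\tau^*$ with probability $\Omega(1/K)$. Under $\tau^*$, a program can see which index a proof came from. We then disable the indices one at a time, and find a training example on which the hypothesis depends.

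\subsection{Overview of Theorem~\ref{thm:axioms}: The axioms}

The first part follows from Theorem~\ref{thm:task}. For the second we use R\'enyi DP of order $1+\eta$, which satisfies the axioms and is scaled by subsampling. It forbids infinite likelihood ratios, so our algorithm occasionally guesses a signature at random. With short signatures, this bounds the likelihood ratio under the revealing tag by $K^{O(1)}$. That tag is used with probability $O(1/K)$, so a small moment of the ratio is bounded.

\section{Discussion and Related Work}\label{sec:discussion}

\noindent{\bf Limits of our results.}
Some hardness assumption is needed. The only inefficient step in the amplification of \cite{BGH23} is correlated sampling, and they make it efficient if non-uniform one-way functions do not exist. We do not know whether one-way functions suffice for Theorem~\ref{thm:task}, or whether Theorem~\ref{thm:pac} holds without obfuscation. We also leave open whether axioms with efficient scaling give efficient DP with the weak guarantee $\delta=o(1/m)$. Our tasks are cryptographic, so they rule out general transformations and do not give lower bounds for specific natural problems.

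\pparagraph{Pure versus approximate DP.}
The two notions are known to differ in sample complexity \cite{BNS13,SU15}. For learning classes of polynomial-size circuits, such gaps are at most polynomial. When $\delta$ is well below the reciprocal of the number of outputs, mixing in a uniform output gives pure DP efficiently; see \cite{LWMW25} for this and stronger purification results. Georgiev and Hopkins \cite{GH22} show that, unless $\mathsf{NP}=\mathsf{RP}$, efficient pure learners for parities cannot have the optimal dependence on the failure probability. Noivirt, Sorrell, and Tsfadia \cite{NST26} deduce that efficient conversions from replicability to pure DP must lose in that parameter. Parities do have an efficient pure learner. To our knowledge, Theorem~\ref{thm:pac} gives the first class of polynomial-size circuits with an efficient approximate learner and no efficient pure one.

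\pparagraph{Related Work.}
Bun et al.\ \cite{BGH23} give a statistical task that is easy with DP and hard with replicability. This shows that their route to amplification, which passes through replicability, cannot be made efficient. It does not exclude other routes. Bun and Zhandry \cite{BZ16} and Bun, Cohen, and Desai \cite{BCD24} give efficiently learnable classes that are hard to learn privately. Their hardness applies to approximate DP as well, so it does not separate one small $\delta$ from another.

The use of signatures and traitor tracing in privacy lower bounds goes back to \cite{DNRRV09}. The closest precursor to our task is due to Bun, Chen, and Vadhan \cite{BCV16}, who separate computational from statistical DP by asking for a witness-indistinguishable proof about a signed record. Their proofs always determine the record, whereas ours do so only under a hidden tag.

Proofs that are statistically hiding but extractable with small probability come from work on two-message arguments \cite{KKS18,LVW20}. The systems in Appendix~\ref{app:proofs} are variants of these, built from the oblivious transfer of \cite{NP01} and the proofs of \cite{Blu86,GS08}. We give them in full because we need perfect hiding for malicious parameters and extraction with probability $\Theta(1/K)$. The ordering of examples in Theorem~\ref{thm:pac} is in the spirit of the one-way sequences of \cite{Blu94,Bun20}. Each of its two tracing stages uses the linear tracing method of \cite{BSW06,BZ14}.

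\section{Preliminaries}\label{sec:prelims}

\subsection{Tagged proof systems}

\begin{definition}[Tagged proof system]\label{def:tagged}
A \emph{tagged proof system} has four polynomial-time algorithms. For a tag $\tau^*\in[2^\lambda]$, $\Setup(\tau^*)$ outputs a string $\crs$, a verification key $v$ that is uniquely determined by $\crs$, and an extraction key $\xk$. For a circuit $C$ and an input with $C(w)=1$, $\Prove(\crs,\tau,C,w)$ outputs a proof $\pi$. The algorithms $\Verify(\crs,v,\tau,C,\pi)$ and $\Ext(\xk,C,\pi)$ are deterministic. We require the following, against adversaries of size $\poly(\lambda K)$.
\begin{enumerate}
\item {\bf Completeness.} With keys from $\Setup$, an honest proof under any tag is always accepted.
\item {\bf Hiding.} For \emph{every} string $\crs$ there are at most two \emph{exposed} tags. Under any other tag $\tau$, and for every $C$, the distribution of $\Prove(\crs,\tau,C,w)$ is the same for all satisfying $w$.
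\item {\bf Secret tag.} There is one distribution $U$ such that, for every $\tau^*$, the pair $(\crs,v)$ from $\Setup(\tau^*)$ can be distinguished from $U$ only with tiny advantage.
\item {\bf Extraction.} Given $\crs$ from $\Setup(\tau^*)$, an adversary has tiny probability of finding $(C,\pi)$ that is accepted under $\tau^*$ while $C(\Ext(\xk,C,\pi))=0$.
\end{enumerate}
The system is \emph{public} if $v$ is empty and no pair $(C,\pi)$ as in item 4 exists.
\end{definition}

\begin{lemma}[Proved in Appendix~\ref{app:proofs}]\label{lem:exist}
$K$-secure DDH gives a tagged proof system. $K$-secure SXDH gives a public one. The algorithms do not depend on $K$.
\end{lemma}

\begin{lemma}[The secret tag cannot be avoided]\label{lem:hit}
Let $\tau^*$ be uniform in $[K]$. Let $A$ be an adversary of size $\poly(\lambda K)$ that receives $(\crs,v)$ from $\Setup(\tau^*)$ and outputs an element of $[K]\cup\{\bot\}$. Then
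\[
\Pr[A=\tau^*]\ge\Pr[A\ne\bot]/K-\tny.
\]
\end{lemma}
\begin{proof}
Replacing $(\crs,v)$ by a draw from $U$ changes both probabilities by tiny amounts. After the replacement, the output of $A$ is independent of $\tau^*$.
\end{proof}

\subsection{Private selection and private proving}

Let $\eps\in(0,1]$ and let $s\ge1$ be an integer. By \emph{$(\eps,s)$-noise} we mean a random integer $Z\in[-s,s]$ with $\Pr[Z=z]$ proportional to $(1+\eps)^{-|z|}$. Adding it to an integer query of sensitivity one is $(\eps,2^{-\eps s})$-DP. Indeed, a shift by one changes each probability by a factor of at most $1+\eps$, except at an endpoint, whose mass is at most $(1+\eps)^{-s}\le2^{-\eps s}$. We use the following form of stable selection.

\begin{lemma}[Voting]\label{lem:vote}
Suppose each record votes for one value or abstains. There is an efficient $(\eps,2^{-\eps s})$-DP algorithm $\Vote_{\eps,s}$ whose output is either $\bot$ or a value with at least $4s$ votes. If at least $8s$ votes are cast and all agree, it outputs their value.
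\end{lemma}
\begin{proof}
The score of a value is its number of votes minus the number of other votes, halved and rounded down. Scores have sensitivity one, and so does their maximum $q$. Output the value of highest score if $q+Z\ge3s$, where $Z$ is $(\eps,s)$-noise, and output $\bot$ otherwise. The claims about the output follow from $|Z|\le s$.

If $q<2s$ on two neighbors, both runs output $\bot$. Otherwise one value has score at least $2s-1\ge1$ on both. It then has a strict majority of the votes on both, so the two outputs are the same function of $q+Z$.
\end{proof}

\begin{lemma}[Private proving]\label{lem:wrap}
Suppose each value $z$ specifies a string $\crs_z$, a circuit $C_z$, and a set of \emph{eligible} records, each of which contains a satisfying input of $C_z$. Let $\Sel$ be an $(\eps,\delta_0)$-DP algorithm that outputs either $\bot$ or a value $z$ for which its input has at least $c\ge2$ eligible records. Define $\mcM(S)$ as follows.
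\begin{enumerate}
\item Run $z\gets\Sel(S)$. If $z=\bot$, output $\bot$.
\item Draw a uniform $\tau\in[K]$, and take $w$ from a uniform eligible record of $S$.
\item Output $(z,\tau,\Prove(\crs_z,\tau,C_z,w))$.
\end{enumerate}
Then $\mcM$ is $(\eps,\delta_0+2/(Kc))$-DP.
\end{lemma}
\begin{proof}
Fix neighbors $S,S'$ and an event $E$. Let $g_S(z)$ be the probability of $E$ when $\mcM(S)$ is continued from the value $z$, and let it be $0$ if this is undefined. Define $g_{S'}$ likewise. Clearly $g_S(\bot)=g_{S'}(\bot)$.

Let $z\ne\bot$ be a possible output of $\Sel(S)$. Then $S$ has at least $c$ eligible records, and $S'$ has at least one. The two choices of $w$ can be coupled to agree with probability $1-1/c$, independently of $\tau$. By hiding, a disagreement matters only if $\tau$ is exposed for $\crs_z$. Hence $g_S(z)\le g_{S'}(z)+2/(Kc)$. Since $g_{S'}$ takes values in $[0,1]$, the privacy of $\Sel$ gives
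\[
\Pr[\mcM(S)\in E]\le\mathbb E\,g_{S'}(\Sel(S))+\frac2{Kc}\le e^\eps\,\mathbb E\,g_{S'}(\Sel(S'))+\delta_0+\frac2{Kc}.
\]
The last expectation is $\Pr[\mcM(S')\in E]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:task}: Subsampling is optimal}\label{sec:task}

\begin{thmone}[Formal version]
Let $\eps\in(0,1]$, $n\le\poly(\lambda)$, and $\delta\le1/n$ satisfy $n\ge(16/\eps)\log_2(2/\delta)$. Put $K=\lceil16/(n\delta)\rceil$, and assume that $\log K=o(\lambda)$ and DDH is $K$-secure. There is a statistical task with the following properties.
\begin{enumerate}
\item An efficient $(\eps,\delta)$-DP algorithm on $n$ samples solves it with probability $1$.
\item If an efficient $(\lambda/2,\delta')$-DP algorithm on $m$ samples solves it with probability $\gamma\ge1/\poly(\lambda)$, then $\delta'\ge\gamma n\delta/(18m)$.
\end{enumerate}
\end{thmone}

\subsection{The task}\label{sec:thetask}

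Fix a tagged proof system and a perfectly correct, stateless signature scheme for $\kappa$-bit messages. Let $C_\vk(u,\sigma)$ be the circuit that checks that $\sigma$ is a signature on $u$ under $\vk$. A record is a triple $(\pp,u,\sigma)$ with $\pp=(\crs,\vk)$. It is \emph{valid} if $C_\vk(u,\sigma)=1$.

There is one distribution for each $\tau^*\in[K]$, each output $(\crs,v,\xk)$ of $\Setup(\tau^*)$, and each key pair of the signature scheme. It draws a uniform $u\in\{0,1\}^\kappa$, signs it, and outputs $(\pp,u,\sigma)$. The valid answers are the triples $(\pp,\tau,\pi)$ such that
\[
\tau\in[K]\qquad\text{and}\qquad\Verify(\crs,v,\tau,C_\vk,\pi)\text{ accepts}.
\]
This set depends only on the distribution, because $\crs$ determines $v$.

\subsection{Every efficient algorithm exposes a record}

We allow any $\kappa\le\lambda$ in the next lemma, so that we can reuse it in Section~\ref{sec:axioms}.

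\begin{lemma}[Tracing]\label{lem:trace}
Let $\mcM'$ be an efficient $(\eps',\delta')$-DP algorithm on $m$ samples that solves the task with probability $\gamma$. Then
\[
\gamma/K\le m\big(\delta'+e^{\eps'}2^{-\kappa}\big)+\varphi+\tny,
\]
where $\varphi$ is the success probability of a signature forger that makes $m$ signing queries and runs $\Setup$, $\mcM'$, and $\Ext$ once each.
\end{lemma}
\begin{proof}
Draw $\tau^*$ uniformly from $[K]$, generate all keys, and draw a sample $S$ with messages $u_1,\dots,u_m$. Run $\mcM'(S)$ and apply $\Ext(\xk,C_\vk,\cdot)$ to the proof in its output. Call the result $(\hat u,\hat\sigma)$.

Given only $(\crs,v)$, an adversary can generate the signature keys and $S$, run $\mcM'$, and output the tag of the answer if the answer is valid. By Lemma~\ref{lem:hit}, the answer is valid and has tag $\tau^*$ with probability at least $\gamma/K-\tny$. By extraction, $C_\vk(\hat u,\hat\sigma)=1$ with probability at least $\gamma/K-\tny$. If in addition $\hat u\notin\{u_1,\dots,u_m\}$, then $(\hat u,\hat\sigma)$ is a forgery. Therefore
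\[
\sum_{r=1}^m\Pr[\hat u=u_r]\ge\gamma/K-\varphi-\tny.
\]

Fix $r$, and let $S'$ be $S$ with record $r$ replaced by a fixed dummy record. Let $\hat u'$ be the message extracted from $\mcM'(S')$. It is independent of $u_r$, so $\Pr[\hat u'=u_r]\le2^{-\kappa}$. Once the keys and $S$ are fixed, the outputs from which $u_r$ is extracted form a fixed event. Applying DP to that event and averaging gives $\Pr[\hat u=u_r]\le e^{\eps'}2^{-\kappa}+\delta'$. Summing over $r$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:task}]
DDH gives a one-way function, and hence a $K$-secure signature scheme \cite{Rom90}. We use it with $\kappa=\lambda$.

For the upper bound, let each valid record vote for its $\pp$. Apply Lemma~\ref{lem:wrap} with $\Sel=\Vote_{\eps,s}$ and $s=\lfloor n/8\rfloor\ge n/16$. The records eligible for $\pp$ are its voters, so we may take $c=4s\ge n/4$. The algorithm is $(\eps,\delta)$-DP because
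\[
2^{-\eps s}+\frac2{Kc}\le\frac\delta2+\frac8{Kn}\le\delta.
\]
On a sample from a distribution of the task, all $n\ge8s$ records vote for the true $\pp$. The answer is then valid by completeness.

For the lower bound, apply Lemma~\ref{lem:trace}. Both $\varphi$ and $me^{\lambda/2}2^{-\lambda}$ are tiny, so $m\delta'\ge(1-o(1))\gamma/K$. Finally, $n\delta\le1$ gives $K\le17/(n\delta)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:pac}: PAC learning}\label{sec:pac}

\begin{thmtwo}[Formal version]
Assume $K$-secure SXDH and $K$-secure indistinguishability obfuscation. There is a class $\mathcal F$ of $\poly(\lambda)$-size circuits with the following properties.
\begin{enumerate}
\item For all $\alpha,\beta,\eps\in(0,1]$ and every $n\ge\poly(\lambda,1/\alpha,1/\eps,\log(1/\beta))$, there is an $(\alpha,\beta)$-PAC learner for $\mathcal F$ that uses $n$ examples, runs in polynomial time, and is $(\eps,O(1/(\alpha Kn)))$-DP.
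\item If an efficient $(1/4,1/2)$-PAC learner for $\mathcal F$ uses $m$ examples and is $(O(\log\lambda),\delta')$-DP, then $\delta'\ge1/(5Km)$.
\end{enumerate}
\end{thmtwo}

Taking $K=2^{\lfloor\lambda^a\rfloor}$ gives the statement in the introduction. An efficient replicable learner can be converted to an efficient $(1,2^{-\lambda})$-DP learner \cite[Theorem~3.1]{BGH23}, so the second item also rules out efficient replicable learning.

\subsection{The concept class}

Along with $\iO$ and a public tagged proof system, we use three standard tools. Each is $K$-secure under our assumptions.
\begin{enumerate}
\item A pseudorandom function $F_k:[2^\lambda]\to\{0,1\}$ and a perfectly binding commitment. Both follow from DDH.
\item A non-interactive zero-knowledge (NIZK) proof for $\mathsf{NP}$, from SXDH \cite{GS08}. Under an honest reference string it is perfectly complete and perfectly sound. An efficient simulator produces a reference string and then answers any number of statements without witnesses. On adaptively chosen true statements, this is indistinguishable from honest proving.
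\item A \emph{puncturable} deterministic signature scheme for messages in $[2^\lambda]$ \cite{BZ14,BSW16}. For every $j$, an adversary who may request all signatures except the one on $j$ cannot distinguish the real key $\vk$ from a \emph{punctured} key. Except with probability $2^{-\lambda}$, no signature on $j$ is valid under the punctured key.
\end{enumerate}
For the third tool, the signature on $i$ is $F'(i)$, where $F'$ is a puncturable pseudorandom function with $\lambda$-bit outputs. The key $\vk$ is an obfuscation of the test $G(\sigma)=G(F'(i))$, where $G$ is a length-doubling pseudorandom generator. The punctured key has a uniform string in place of $G(F'(j))$.

The public parameters are $\pp=(\crs,\vk,\com,\crs')$. When they are generated honestly, $\crs$ comes from $\Setup(\tau^*)$ with $\tau^*$ uniform in $[K]$, $\vk$ is a signature key, $\com$ is a commitment to a key $k$, and $\crs'$ is an NIZK reference string. For $\theta,i\in[2^\lambda]$, define the following circuits.
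\begin{itemize}
\item $C_\theta(j,\sigma)$ accepts if $1\le j\le\theta$ and $\sigma$ is a valid signature on $j$.
\item $V_i(\theta,\tau,\pi)$ accepts if $\theta<i$, $\tau\in[K]$, and $\pi$ is an accepted proof for $C_\theta$ under tag $\tau$.
\item $\Zero(\theta,\tau,\pi)$ always rejects.
\end{itemize}
The circuits $V_i$ and $\Zero$, and their variants in Section~\ref{sec:paclower}, are padded to one size $\poly(\lambda)$.

An example is a tuple $x=(\pp,i,\sigma,P,\psi)$, and $i$ is its \emph{index}. It is \emph{well-formed} if $\sigma$ is a valid signature on $i$ and $\psi$ is an accepted NIZK proof of the following statement.
\begin{quote}
There is a key $k$ such that $\com$ commits to $k$, and $P$ is an obfuscation of $V_i$ if $F_k(i)=1$ and of $\Zero$ if $F_k(i)=0$.
\end{quote}
The class $\mathcal F$ has one concept $f_\pp$ for each honestly generated $\pp$. We set $f_\pp(x)=F_k(i)$ if $x$ is well-formed and carries this $\pp$, and $f_\pp(x)=0$ otherwise.

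\subsection{The private learner}

Let $s=\lfloor\alpha n/16\rfloor$ and $\eps_0=\eps/(\lambda+2)$. Each $Z$ below is fresh $(\eps_0,s)$-noise.
\begin{enumerate}
\item Let every well-formed example with label $1$ vote for its $\pp$, and run $\Vote_{\eps_0,s}$. On $\bot$, output the zero hypothesis. Otherwise let $\cnt(t)$ be the number of voters for the selected $\pp$ whose index is at most $t$.
\item Start with $\mathrm{lo}=0$ and $\mathrm{hi}=2^\lambda$. Repeat $\lambda$ times: take the midpoint $t$, set $\mathrm{hi}=t$ if $\cnt(t)+Z\ge2s$, and set $\mathrm{lo}=t$ otherwise. Let $\theta=\mathrm{hi}$.
\item Let $\xi=1$ if $\cnt(\theta)-\cnt(\theta-1)+Z>s$, and let $\xi=0$ otherwise.
\item Take $(j,\sigma)$ from a uniform voter for $\pp$ with index at most $\theta$. Draw a uniform $\tau\in[K]$ and compute $\pi\gets\Prove(\crs,\tau,C_\theta,(j,\sigma))$.
\item Output the following hypothesis. On a well-formed example $(\pp,i,\sigma,P,\psi)$ with the selected $\pp$, it returns $P(\theta,\tau,\pi)$ if $i>\theta$ and $\xi$ if $i=\theta$. In all other cases it returns $0$.
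\end{enumerate}

\begin{proof}[Proof of the first item]
The search maintains $\cnt(\mathrm{lo})<3s$ and $\cnt(\mathrm{hi})\ge s$. So $\cnt(\theta-1)<3s$ and $\cnt(\theta)\ge s$ on every dataset.

By basic composition, the choice of $z=(\pp,\theta,\xi)$ is $(\eps,(\lambda+2)2^{-\eps_0s})$-DP. The hypothesis is a function of $(z,\tau,\pi)$. By Lemma~\ref{lem:wrap} with $c=s$, the learner is $(\eps,\delta)$-DP for
\[
\delta=(\lambda+2)2^{-\eps_0s}+\frac2{Ks}.
\]
This is at most $3/(Ks)=O(1/(\alpha Kn))$ once $s\ge\poly(\lambda,1/\eps)$.

Now let the sample be labeled by $f_\pp$. The voters are exactly the positive examples, and they all vote for $\pp$. If the vote returns $\bot$, there are fewer than $8s$ of them, so the zero hypothesis makes fewer than $8s$ training errors.

Otherwise, the hypothesis can err only on well-formed examples that carry $\pp$. If $i>\theta$, then $V_i(\theta,\tau,\pi)=1$ by completeness. Soundness of the NIZK and binding of $\com$ then give $P(\theta,\tau,\pi)=F_k(i)$, which is the correct label. Fewer than $3s$ training errors have $i<\theta$. Consider $i=\theta$. If $\xi=1$, some positive example has index $\theta$, so $F_k(\theta)=1$ and there is no error. If $\xi=0$, there are at most $2s$ errors.

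Thus the training error is always at most $8s/n\le\alpha/2$. There are $2^{\poly(\lambda)}$ possible hypotheses. A Chernoff bound and a union bound show that the true error is at most $\alpha$ with probability $1-\beta$.
\end{proof}

\subsection{Tracing an arbitrary hypothesis}\label{sec:paclower}

Fix a learner as in the second item, and let $N=\lambda Km^2$. We run the learner in a simulated experiment. Generate $\tau^*$, $\crs$, $\xk$, and $\vk$ honestly, and let $\sigma_i$ be the signature on $i$. Let $\crs'$ come from the NIZK simulator, and let $\com$ commit to the zero string. Draw independent uniform labels $b_1,\dots,b_N$.

For a circuit $V$, let $\Exm(i,V)$ be the random example $(\pp,i,\sigma_i,P,\psi)$ in which $\psi$ is simulated and
\[
P\gets\iO(V)\ \text{ if }b_i=1,\qquad P\gets\iO(\Zero)\ \text{ if }b_i=0.
\]
Draw $i_1,\dots,i_m$ uniformly from $[N]$, and give the learner the labeled examples $(\Exm(i_r,V_{i_r}),b_{i_r})$. Let $h$ be its hypothesis. With the keys, the labels, and $h$ fixed, define
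\[
a(i,V)=\Pr[h(\Exm(i,V))=b_i].
\]
There is one tiny function $\nu$ such that, for all keys, labels, and hypotheses,
\begin{equation}\label{eq:io}
|a(i,V)-a(i,V')|\le\nu\qquad\text{whenever $V$ and $V'$ compute the same function.}
\end{equation}
This follows from the security of $\iO$, since a non-uniform distinguisher can hardwire the worst choice for each $\lambda$.

\subsubsection{Tracing to a tag}

For $0\le t\le K$, let $V_i^t$ be $V_i$ restricted to tags $\tau\le t$, with $V_i^0=\Zero$ and $V_i^K=V_i$. Put $A_t=\frac1N\sum_{i=1}^Na(i,V_i^t)$.

\begin{claim}\label{clm:gap}
$\Pr[A_K-A_0\ge0.1]\ge1/2-o(1)$.
\end{claim}
\begin{proof}
Consider honest parameters, and the distribution that picks a uniform $i\in[N]$ and honestly generates a well-formed example with index $i$. Run the learner and test whether $h$ is correct on a $0.73$ fraction of $\lambda$ fresh examples. The test passes with probability at least $1/2-o(1)$.

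Now simulate the NIZK, then replace $\com$ by a commitment to zero, and then replace the values of $F_k$ by the bits $b_i$. Each change is indistinguishable, and together they give the simulated experiment. So the test still passes with probability at least $1/2-o(1)$. By Hoeffding's inequality, $\Pr[A_K\ge0.7]\ge1/2-o(1)$.

Next, condition on the keys, the training set, and $h$. The labels of the indices that were not drawn remain independent and uniform, and $\Exm(i,\Zero)$ does not depend on $b_i$. For these indices, the values $a(i,\Zero)\in[0,1]$ are independent with mean $1/2$. Since $m/N\le1/\lambda$, Hoeffding's inequality gives $A_0\le0.6$ with probability $1-o(1)$.
\end{proof}

\begin{claim}\label{clm:tag}
$\Pr[A_{\tau^*}-A_{\tau^*-1}\ge0.06/K]\ge1/(3K)$.
\end{claim}
\begin{proof}
Given only $\crs$, an adversary of size $\poly(\lambda K)$ can run the experiment and estimate every $A_t$ to within $0.01/K$, with tiny failure probability. Let it output some $t\in[K]$ for which the estimate of $A_t-A_{t-1}$ is at least $0.08/K$, or $\bot$ if there is none.

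When $A_K-A_0\ge0.1$, some difference $A_t-A_{t-1}$ is at least $0.1/K$. So by Claim~\ref{clm:gap}, the adversary outputs a tag with probability at least $1/2-o(1)$. By Lemma~\ref{lem:hit}, it outputs $\tau^*$ with probability at least $(1/2-o(1))/K$. If the estimates are accurate, the true difference at its output is at least $0.06/K$.
\end{proof}

\subsubsection{Tracing to an index}

For $0\le j<i$, let $W_i^j$ accept $(\theta,\tau,\pi)$ if $V_i$ accepts it and either
\begin{itemize}
\item $\tau<\tau^*$, or
\item $\tau=\tau^*$ and the index in $\Ext(\xk,C_\theta,\pi)$ is at most $j$.
\end{itemize}
For $j\in[N]$, define
\[
\Delta_j=\frac1N\sum_{i=j+1}^N\big(a(i,W_i^j)-a(i,W_i^{j-1})\big).
\]
We say that $j$ is \emph{accused} if $\Delta_j\ge0.05/(KN)$.

\begin{claim}\label{clm:accuse}
With probability at least $1/(3K)$, some index is accused.
\end{claim}
\begin{proof}
The proof system is public, so extraction never fails. Whenever $V_i$ accepts $(\theta,\tau^*,\pi)$, the extracted index therefore lies between $1$ and $\theta\le i-1$. Hence $W_i^0$ is equivalent to $V_i^{\tau^*-1}$, and $W_i^{i-1}$ is equivalent to $V_i^{\tau^*}$. Telescoping and using \eqref{eq:io},
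\[
\sum_{j=1}^N\Delta_j=\frac1N\sum_{i=1}^N\big(a(i,W_i^{i-1})-a(i,W_i^0)\big)\ge A_{\tau^*}-A_{\tau^*-1}-2\nu.
\]
In the event of Claim~\ref{clm:tag}, this is at least $0.05/K$.
\end{proof}

\begin{claim}\label{clm:innocent}
Fix $j$ and the indices $i_1,\dots,i_m$, and optionally replace one training example by a fixed dummy. If none of the remaining examples has index $j$, then $j$ is accused with tiny probability. The bound is uniform over these choices.
\end{claim}
\begin{proof}
Consider the test that runs the experiment, estimates $\Delta_j$ to within $0.01/(KN)$ with tiny failure probability, and accepts if the estimate is at least $0.03/(KN)$. The test has size $\poly(\lambda K)$. It never uses $\sigma_j$, because $\Delta_j$ involves only examples with index $i>j$. Its acceptance probability is at least $\Pr[j\text{ is accused}]-\tny$.

Replace $\vk$ by a key punctured at $j$. This changes the acceptance probability by a tiny amount. Except with probability $2^{-\lambda}$, there is now no valid signature on $j$, so no accepted proof under $\tau^*$ has extracted index $j$. Then $W_i^j$ and $W_i^{j-1}$ are equivalent for every $i>j$. By \eqref{eq:io}, $\Delta_j\le\nu$, and the test accepts with tiny probability. Uniformity follows by hardwiring the worst choices for each $\lambda$.
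\end{proof}

\begin{proof}[Proof of the second item]
The indices $i_1,\dots,i_m$ are distinct except with probability $m^2/N=1/(\lambda K)$. By Claim~\ref{clm:innocent} and a union bound over $[N]$, the probability that an index outside the sample is accused is tiny. So by Claim~\ref{clm:accuse}, with probability at least $1/(4K)$ the indices are distinct and one of them is accused. For some $r\in[m]$, then,
\[
\Pr[\text{the indices are distinct and $i_r$ is accused}]\ge\frac1{4Km}.
\]
If example $r$ is replaced by the dummy, this probability is tiny by Claim~\ref{clm:innocent}. Once the keys, the labels, and the original training set are fixed, the hypotheses that accuse $i_r$ form a fixed event. Applying DP to that event and averaging gives
\[
\frac1{4Km}\le\lambda^{O(1)}\cdot\tny+\delta'.
\]
Hence $\delta'\ge1/(5Km)$ for large $\lambda$.
\end{proof}

\section{Proof of Theorem~\ref{thm:axioms}: The axioms do not imply DP efficiently}\label{sec:axioms}

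\begin{proof}[Proof of the first part]
By decreasing the parameters, we may assume they are rational, with $\eps\le1$ and $\delta(n)\le1/n$. Since $\delta(n)=2^{-o(n)}$, some constant $n$ satisfies $n\ge(16/\eps)\log_2(2/\delta(n))$. Apply Theorem~\ref{thm:task} with this $n$. Here $K$ is a constant, so ordinary DDH suffices. The honest algorithm is $\mcP$-private and never fails. Every efficient $(1,\delta')$-DP algorithm that succeeds with probability $1/2$ has $\delta'=\Omega(1/m)$, which is not negligible.
\end{proof}

The rest of this section proves the second part.

\subsection{A measure with efficient scaling}

Let $\eta=1/(2c_0+4)$, with $c_0$ as in Assumption~\ref{ass:short}. For distributions $P$ and $Q$, write
\[
\Phi(P\|Q)=\sum_yP(y)^{1+\eta}Q(y)^{-\eta}.
\]
Then $\eta^{-1}\ln\Phi$ is the R\'enyi divergence of order $1+\eta$, as used in R\'enyi DP \cite{Mir17}. Let $\Phi(\mcM)$ be the maximum of $\Phi(\mcM(S)\|\mcM(S'))$ over neighbors, and define
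\[
\mcP_\eta(\mcM)=\big(\eta^{-1}\ln\Phi(\mcM)\big)^{1/(1+\eta)}.
\]
Blanc et al.\ verify the axioms for order $2$ \cite[Appendix~B]{BPP25}. We need a smaller order.

\begin{lemma}\label{lem:subsample}
Let $\mcM'$ run $\mcM$ on a uniform ordered subsample of $n$ out of $kn$ records, where $k\ge2$. Then $\Phi(\mcM')\le1+4\Phi(\mcM)/k^{1+\eta}$.
\end{lemma}
\begin{proof}
Assume $\Phi(\mcM)$ is finite. Let $q=1/k$, and take neighbors that differ in position $1$. To draw the subsample, choose an ordered tuple of $n$ other positions and a uniform slot, and overwrite that slot by position $1$ with probability $q$. Since $\Phi$ is jointly convex, we may fix the tuple and the slot. The two output distributions are then
\[
\mu=(1-q)R+qP\qquad\text{and}\qquad\mu'=(1-q)R+qQ,
\]
where $P,Q,R$ are the output distributions of $\mcM$ on three datasets that agree outside the slot.

For $t\ge-1$ we have $(1+t)^{1+\eta}\le1+(1+\eta)t+|t|^{1+\eta}$. This follows by integrating $|(1+t)^\eta-1|\le|t|^\eta$. Apply it with $t=\mu(y)/\mu'(y)-1$ and average over $y\sim\mu'$. The linear term vanishes, and so
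\begin{align*}
\Phi(\mu\|\mu')-1&\le\sum_y\frac{|\mu(y)-\mu'(y)|^{1+\eta}}{\mu'(y)^\eta}\\
&\le\frac{q^{1+\eta}}{(1-q)^\eta}\sum_y\frac{P(y)^{1+\eta}+Q(y)^{1+\eta}}{R(y)^\eta}\le4q^{1+\eta}\Phi(\mcM).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:renyi}
$\mcP_\eta$ satisfies all four axioms, and linear scalability is achieved by subsampling.
\end{lemma}
\begin{proof}
Preprocessing maps neighbors to equal or neighboring datasets, which gives the first axiom.

If $\mcM$ is $\mcP_\eta$-private, its output distributions on neighbors have KL divergence at most $1$. By Pinsker's inequality, their total variation distance is at most $0.71$. Replacing one record by an independent copy shows that this record is among the adversary's $n$ guesses with probability at most $0.71+n/(100n^2)<0.9$. This gives the second axiom.

R\'enyi divergence adds under joint release, so $\ell$ algorithms of measure at most $\eps$ compose to measure at most $\eps\ell^{1/(1+\eta)}$. This gives the third axiom.

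Finally, a $\mcP_\eta$-private algorithm has $\Phi(\mcM)\le e^\eta$. By Lemma~\ref{lem:subsample}, subsampling it gives measure $O(1/k)$, and leaves the output distribution on i.i.d.\ data unchanged.
\end{proof}

\subsection{A hard task with a $\mcP_\eta$-private algorithm}

Take the union, over all $\kappa\in[\lambda]$, of the tasks of Section~\ref{sec:thetask} with short signatures at parameter $\kappa$ and with $K=\lceil2^{\kappa/2}\rceil$ tags. We include $\kappa$ in $\pp$, and pad $\pp$ to a fixed length $L=\poly(\lambda)\ge\lambda$. Every string of length $L$ is parsed as some triple $(\kappa,\crs,\vk)$. Let $\Omega_\kappa=\{0,1\}^\kappa\times\Sigma_\kappa$, and let $c_S(\pp)$ count the valid records of $S$ that carry $\pp$.

The following algorithm $\mcM$ uses $n=L+\lambda$ records.
\begin{enumerate}
\item Draw $\pp\in\{0,1\}^L$ with probability proportional to $2^{c_S(\pp)}$. This determines $\kappa$ and $K$. Draw a uniform $\tau\in[K]$.
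\item With probability $1/\lambda$, abort. With probability $1/\lambda$, draw $w$ uniformly from $\Omega_\kappa$. Otherwise pick a uniform record, let $w$ be its pair $(u,\sigma)$ if it carries $\pp$, and abort if it does not.
\item Abort if $C_\vk(w)=0$. Otherwise output $(\pp,\tau,\Prove(\crs,\tau,C_\vk,w))$.
\end{enumerate}
On an abort, the output is $(\pp,\tau,\bot)$. The first step is efficient because at most $n$ strings have a nonzero count. On a sample from a distribution of the task, it selects the true $\pp$ with probability at least $1-2^{-\lambda}$. So $\mcM$ fails with probability at most $2/\lambda+2^{-\lambda}$.

\begin{lemma}\label{lem:moment}
$\Phi(\mcM)\le10$ for $\lambda\ge4$.
\end{lemma}
\begin{proof}
Fix neighbors $S,S'$. The probability of each $\pp$ changes by a factor of at most $4$. Thus
\[
\Phi(\mcM(S)\|\mcM(S'))\le4^\eta\,\mathbb E[\Phi_\pp],
\]
where $\pp$ is drawn as in $\mcM(S)$ and $\Phi_\pp$ compares the two outputs conditioned on $\pp$. We have $\Phi_\pp=1$ except for the at most two strings carried by the differing records. Consider such a string.

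The outcome of steps 2 and 3, before proving, is either an abort or a valid $w$. Each outcome has probability at least $1/(\lambda|\Omega_\kappa|)$, and its probabilities under $S$ and $S'$ differ by at most $1/n\le1/\lambda$. Under any tag, the likelihood ratio is therefore at most $1+|\Omega_\kappa|\le2^{(c_0+2)\kappa}$. The $\eta$th power of this bound is $2^{\kappa/2}\le K$.

Suppose $c_S(\pp)\ge2$. Under an unexposed tag, the output depends on the data only through whether there is an abort. An abort has probability at least $1/\lambda$, so its likelihood ratio is at most $2$. The probability of not aborting is $(1-2/\lambda)c_S(\pp)/n$ plus a nonnegative term that does not depend on $S$. Since $c_{S'}(\pp)\ge c_S(\pp)/2$, this ratio is also at most $2$. Hence $\Phi_\pp\le2^\eta+(2/K)\cdot K\le4$.

If $c_S(\pp)\le1$, then $\pp$ is selected with probability at most $2^{1-L}$, and $\Phi_\pp\le2^{\lambda/2}$. The at most two strings of this kind contribute at most $1$ to the expectation. Altogether $\mathbb E[\Phi_\pp]\le5$, and $4^\eta\le2$.
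\end{proof}

\begin{proof}[Proof of the second part]
By Lemmas~\ref{lem:subsample} and \ref{lem:moment}, subsampling $\mcM$ by a large enough constant factor gives an efficient $\mcP_\eta$-private algorithm with failure probability $o(1)$. By Lemma~\ref{lem:renyi}, it remains to show that the task is hard for negligible $\delta$.

Let $\mcM'$ be an efficient $(1,\delta')$-DP algorithm on $m$ samples that solves the task with probability $1/2$. There is a polynomial $T=T(\lambda)\ge m$ that bounds the size of the forger in Lemma~\ref{lem:trace} for every $\kappa\le\lambda$. Restrict to the distributions with $\kappa=\lceil4\log_2(\lambda T)\rceil$. Then $K$ is polynomial in $\lambda$, so ordinary DDH suffices. Assumption~\ref{ass:short} gives $\varphi\le2^{-\kappa}$. By Lemma~\ref{lem:trace},
\[
\frac1{2K}\le m\delta'+(em+1)2^{-\kappa}+\lambda^{-\omega(1)}=m\delta'+o(1/K).
\]
Thus $\delta'\ge1/(3Km)$, which is an inverse polynomial.
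\end{proof}

\appendix

\section{Constructing tagged proof systems}\label{app:proofs}

We prove Lemma~\ref{lem:exist}. In both constructions, the prover replaces a string $\crs$ that does not parse as group elements by a fixed default.

\subsection{A commitment with one binding tag}

A key is any triple $\ck=([a],[b],[c])$. For $\tau\in\Z_p$, put
\[
M_\tau=\begin{pmatrix}1&b\\a&c-\tau\end{pmatrix},\qquad\mathbf e=\begin{pmatrix}0\\1\end{pmatrix},\qquad\mathbf k=\begin{pmatrix}-a\\1\end{pmatrix}.
\]
To commit to a bit $\mu$ under tag $\tau$, draw a uniform $r\in\Z_p^2$ and output $[M_\tau r+\mu\mathbf e]$. The opening is $(\mu,r)$.

Since $\det M_\tau=c-ab-\tau$, every key has exactly one tag at which $M_\tau$ is singular. We call it the \emph{binding tag}. Under any other tag, a commitment is a uniform pair of group elements. Under the binding tag, $\mathbf k^{\top}M_\tau=0$ and $\mathbf k^{\top}\mathbf e=1$. So anyone who knows $a$ can \emph{decrypt} a commitment to $[\mu]$, and every valid opening agrees with the decrypted value.

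To generate a key with binding tag $\tau^*$, draw uniform $a,b$ and set $c=ab+\tau^*$. By DDH, this key is indistinguishable from a uniform triple, even given $\tau^*$.

\subsection{A construction from DDH}

We follow the approach of \cite{KKS18}, and run Blum's protocol \cite{Blu86} with a hidden challenge.

$\Setup(\tau^*)$ generates a key $\ck_0$ with binding tag $\tau^*$. It draws $\chi\in\{0,1\}^\lambda$, and for each $j\in[\lambda]$ generates a key $\ck_j$ with binding tag $\chi_j$. Writing $a_j$ for the decryption key of $\ck_j$, it outputs
\[
\crs=(\ck_0,\dots,\ck_\lambda),\qquad v=(\chi,a_1,\dots,a_\lambda),\qquad\xk=a_0.
\]

The standard reduction maps $C$ to a graph $H$, with efficient maps in both directions between satisfying inputs and Hamiltonian cycles. Given a cycle $D$ in $H$, the prover does the following independently for each $j\in[\lambda]$.
\begin{enumerate}
\item Draw a uniform permutation $\rho$ of the vertices. Under key $\ck_0$ and tag $\tau$, commit bit by bit to $\rho$ and to the adjacency matrices $H'$ of $\rho(H)$ and $D'$ of $\rho(D)$.
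\item Let answer $0$ be the openings of $\rho$ and $H'$. Let answer $1$ be the openings of $D'$ and of the entries of $H'$ on the edges of $D'$. Pad both to a fixed length.
\item For each $y\in\{0,1\}$, commit bit by bit to answer $y$ under key $\ck_j$ and tag $y$.
\end{enumerate}
The proof consists of all the commitments. \emph{Test $0$} checks that $\rho$ is a permutation and $H'=\rho(H)$. \emph{Test $1$} checks that $D'$ is a Hamiltonian cycle whose edges are all present in $H'$. For each $j$, the verifier decrypts answer $\chi_j$, checks its openings, and applies test $\chi_j$.

Completeness is clear. The tag is secret because only $\ck_0$ depends on $\tau^*$, and $\ck_0$ is pseudorandom and independent of $v$ and the other keys.

\pparagraph{Hiding.}
Fix any $\crs$, and let $\tau$ differ from the binding tag of $\ck_0$. In each repetition, at least one of the tags $0,1$ is not binding for $\ck_j$. The commitments to that answer are uniform and independent of everything else. Even if the other answer is revealed, the commitments from step 1 that it leaves unopened are also uniform and independent. The opened values are either a uniform $\rho$ together with $\rho(H)$, or a uniform Hamiltonian cycle together with entries equal to $1$. They come with uniform opening randomness. Neither distribution depends on $D$.

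\pparagraph{Extraction.}
The extractor decrypts the commitments from step 1 using $a_0$. If the decrypted values pass both tests in some repetition, then $\rho^{-1}(D')$ is a Hamiltonian cycle of $H$, and the extractor returns the corresponding input of $C$.

Let $\hat\chi_j=1$ if the decrypted values in repetition $j$ pass test $1$, and let $\hat\chi_j=0$ otherwise. If a proof is accepted under $\tau^*$, its decrypted values pass test $\chi_j$ for every $j$. If extraction also fails, they never pass both tests, so $\hat\chi=\chi$. Computing $\hat\chi$ needs only $a_0$. By DDH, replacing $\ck_1,\dots,\ck_\lambda$ with uniform triples changes $\Pr[\hat\chi=\chi]$ by a tiny amount. After the replacement, $\hat\chi$ is independent of $\chi$, and this probability is $2^{-\lambda}$.

\subsection{A public construction from SXDH}

We use Groth--Sahai proofs \cite{GS08} with tagged keys. $\Setup(\tau^*)$ generates one key in $G_1$ and an independent key in $G_2$, both with binding tag $\tau^*$. The extraction key is the decryption key in $G_1$. The tag is secret by SXDH.

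Write $C$ with NAND gates. Give each wire $i\ge1$ two variables $z_i,z_i'\in\Z_p$, and set $z_0=z_0'=1$. Impose the equations
\[
z_iz_0'=z_0z_i',\qquad z_iz_i'=z_iz_0',\qquad z_iz_j'+z_lz_0'=z_0z_0',\qquad z_{\mathrm{out}}z_0'=z_0z_0'.
\]
The first two are imposed for every wire $i$, and the third for every gate $l=\mathrm{NAND}(i,j)$. The solutions are exactly the assignments in which $z=z'$ lists the wire values of an accepting computation. Each equation has the form $\sum_{i,j}\Gamma_{ij}z_iz_j'=0$.

Let $A$ and $B$ be the matrices $M_\tau$ of the two keys. Given the wire values $z$, the prover sends the commitments
\[
c_i=Ar_i+z_i\mathbf e\ \text{ in }G_1,\qquad d_i=Bs_i+z_i\mathbf e\ \text{ in }G_2.
\]
Here $r_i,s_i$ are uniform for $i\ge1$, and $r_0=s_0=0$, so that $c_0=d_0=\mathbf e$ are fixed. For each equation $\Gamma$, the prover draws a uniform $T\in\Z_p^{2\times2}$ and sends
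\[
\Pi=\sum_{i,j}\Gamma_{ij}r_id_j^{\top}+TB^{\top}\ \text{ in }G_2,\qquad\Theta=\sum_{i,j}\Gamma_{ij}z_i\mathbf es_j^{\top}-AT\ \text{ in }G_1.
\]
The verifier uses the bilinear map to check that
\begin{equation}\label{eq:gs}
\sum_{i,j}\Gamma_{ij}c_id_j^{\top}=A\Pi+\Theta B^{\top}.
\end{equation}
For an honest proof, the two sides differ by $\big(\sum_{i,j}\Gamma_{ij}z_iz_j\big)\mathbf e\mathbf e^{\top}=0$. This proves completeness.

\pparagraph{Hiding.}
For any $\crs$, both $A$ and $B$ are invertible under all but at most two tags. Under such a tag, the $c_i$ and $d_i$ with $i\ge1$ are uniform and independent. Each $\Theta$ is uniform and independent because $T$ is. Each $\Pi$ is then determined by \eqref{eq:gs}. So the distribution of the proof does not depend on $z$.

\pparagraph{Extraction.}
Under $\tau^*$, the vectors $\mathbf k,\mathbf k'$ of the two keys satisfy $\mathbf k^{\top}A=0$ and $B^{\top}\mathbf k'=0$. Given any accepted proof, put $z_i=\mathbf k^{\top}c_i$ and $z_j'=d_j^{\top}\mathbf k'$, and note that $z_0=z_0'=1$. Multiplying \eqref{eq:gs} by $\mathbf k^{\top}$ on the left and by $\mathbf k'$ on the right gives $\sum_{i,j}\Gamma_{ij}z_iz_j'=0$ for every equation. Hence $z$ is an accepting computation of $C$. The extractor computes each $[z_i]\in\{[0],[1]\}$ and reads off the input wires. This completes the proof of Lemma~\ref{lem:exist}.

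\end{document}
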